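\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\renewcommand{\O}{\Omega}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\jj}{\mathsf{j}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ls}{\lesssim}

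\begin{document}

\title[The Keller--Rubinstein--Sternberg problem]{The Keller--Rubinstein--Sternberg Problem for General Potentials of High-Dimensional Wells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sharp interface limit of the parabolic Ginzburg--Landau system whose potential vanishes on two closed manifolds. No symmetry or special form of the potential is assumed. If the minimal connections between the wells are nondegenerate, we prove convergence at the optimal rate to any smooth solution of the full limit system, including the transmission condition for the normal derivatives. Without nondegeneracy, and for data of bounded modulated energy, we obtain weak harmonic heat flows whose traces form minimal pairs. An example shows that the transmission condition can fail for degenerate connections, even when the potential depends only on the distance to the wells.
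\end{abstract}

\maketitle

\section{Introduction}

Rubinstein, Sternberg and Keller \cite{RSK1,RSK2} used formal expansions to analyze the system
\begin{equation}\label{GL}
\p_t u_\e=\Delta u_\e-\e^{-2}\p F(u_\e),\qquad u_\e:\O\times(0,T)\to\R^n,
\end{equation}
where $F\ge0$ vanishes on two disjoint manifolds $\mm_\pm$. They predicted that, as $\e\downarrow0$, the domain splits along a hypersurface moving by mean curvature flow (MCF), and that $u_\e$ tends to a harmonic heat flow into $\mm_\pm$ on either side. Two conditions on the interface are needed to close the limit system. The \emph{minimal pair condition}, obtained for minimizers by Lin--Pan--Wang \cite{LPW}, requires the two traces to be the ends of a cheapest connection between the wells. The \emph{transmission condition} relates the two normal derivatives.

The full limit has been justified for several potentials with large symmetry groups. Bronsard--Stoth \cite{BS} treated radial solutions when the wells are concentric circles. Matched expansions in the manner of de Mottoni--Schatzman \cite{dMS} were carried out for the isotropic--nematic transition by Fei--Wang--Zhang--Zhang \cite{FWZZ}, for the orthogonal group by Fei--Lin--Wang--Zhang \cite{FLWZ}, and for concentric spheres by Dong--Wang \cite{DW}. These three works start from a smooth solution of the limit system.

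A second line of work rests on the modulated energy of Fischer--Laux--Simon \cite{FLS}, which Laux--Liu \cite{LL} extended to a system. Liu \cite{Liu} allowed arbitrary wells, with $F$ a truncation of the squared distance to them. He obtained MCF, weak harmonic heat flows and the minimal pair condition, but not the transmission condition. See \cite{W1} for Robin boundary data. X.~Wang \cite{W2} derived a weak transmission condition for the orthogonal group from the conservation laws of that model. For general wells the derivation of the full limit system is listed as open in \cite{W3}.

Here we derive that system for general potentials with nondegenerate minimal connections, for as long as it has a smooth solution. We also show that nondegeneracy cannot be omitted, and we remove the restriction on the form of $F$ from the main theorem of \cite{Liu}.

We first fix the terminology. Let $\mm_\pm\subset\R^n$ be disjoint, smooth, closed, connected submanifolds (points are allowed). Put $\mm=\mm_+\sqcup\mm_-$ and $\dd_\mm=\dist(\cdot,\mm)$. We always assume that
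\begin{equation}\label{F}
\begin{gathered}
F\in C^\infty(\R^n;[0,\infty)),\qquad F^{-1}(0)=\mm,\qquad F\ge c\,\dd_\mm^2\ \text{ near }\mm,\\
u\cdot\p F(u)\ge0\ \text{ for large }|u|.
\end{gathered}
\end{equation}
Let $\dd_\pm(u)$ be the infimum of $\int\sqrt{2F(c)}\,|c'|$ over curves $c$ from $\mm_\pm$ to $u$. The surface tension is $c_F=\dd_-|_{\mm_+}$, and the quasi-distance function is
\[
\dd_F=\min\{\dd_-,\tfrac12c_F\}+\max\{\tfrac12c_F-\dd_+,0\}.
\]
A \emph{minimal connection} is a curve $\gamma\in H^1_{loc}(\R;\R^n)$ with $\dist(\gamma(s),\mm_\pm)\to0$ as $s\to\pm\infty$ and $\int\frac12|\gamma'|^2+F(\gamma)=c_F$. We shall see that, up to translation, it is determined by its \emph{midpoint} $\theta$, the point on it where $\dd_F=c_F/2$. We write $\gamma_\theta$ for the connection with $\gamma_\theta(0)=\theta$, and $K$ for the compact set of all midpoints. The limits $\theta^\pm=\gamma_\theta(\pm\infty)$ exist. Put
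\[
\pi(\theta)=(\theta^+,\theta^-),\qquad \PP=\pi(K)\subset\mm_+\times\mm_-,\qquad \KK=\bigcup_{\theta\in K}\gamma_\theta(\R).
\]
The elements of $\PP$ are the \emph{minimal pairs}.

\begin{definition}
The minimal connections of $F$ are \emph{nondegenerate} if
\begin{itemize}
\item[(N1)] $K$ and $\PP$ are smooth closed submanifolds, not necessarily connected, and $\pi:K\to\PP$ is a submersion;
\item[(N2)] $\dd_++\dd_--c_F\ge c\dist^2(\cdot,\KK)$ near $K$, for some $c>0$.
\end{itemize}
\end{definition}

The function $\dd_++\dd_-$ is smooth near $K$, and (N2) is the Morse--Bott condition at its minimum. Examples are given in Remark \ref{examples}.

Let $\O\subset\R^d$, $d\ge2$, be a bounded smooth domain and let $\mathbf g:\p\O\to\mm_-$ be smooth. We solve \eqref{GL} with $u_\e=\mathbf g$ on $\p\O$ and with an initial datum $u_\e^{in}\in H^1\cap L^\infty$ having the same trace. Let $\Sigma_t=\p\O_t^+$, $\O_t^+\Subset\O$, be a smooth MCF for $t\in[0,T]$, and let $\O_t^-=\O\setminus\overline{\O_t^+}$. We write $r$ for the signed distance to $\Sigma_t$, positive in $\O_t^+$, and $\nu=\nabla r$. The limit system for $v^\pm(\cdot,t):\O_t^\pm\to\mm_\pm$ is
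\begin{subequations}\label{limit}
\begin{align}
\p_tv^\pm-\Delta v^\pm&\perp T_{v^\pm}\mm_\pm&&\text{in }\O_t^\pm,\label{hmf}\\
(v^+,v^-)&\in\PP&&\text{on }\Sigma_t,\label{pair}\\
(\p_\nu v^+,-\p_\nu v^-)&\perp T_{(v^+,v^-)}\PP&&\text{on }\Sigma_t,\label{trans}\\
v^-&=\mathbf g&&\text{on }\p\O.\label{bc}
\end{align}
\end{subequations}
We set $v=v^\pm$ in $\O_t^\pm$. Derivatives of such maps are taken on each side separately. For the short-time solvability of this system see Lin--Wang \cite{LW} and, for general $\PP$ on the torus, X.~Wang \cite{W3}.

As in \cite{FLS,LL,Liu}, we put $\psi_\e=\dd_F\circ u_\e$ and use the modulated energies
\begin{align*}
E_\e(t)&=\int_\O\Big(\frac\e2|\nabla u_\e|^2+\frac1\e F(u_\e)-\xi\cdot\nabla\psi_\e\Big)dx,\\
B_\e(t)&=\int_\O|\psi_\e-c_F\1_{\O_t^+}|\,|\eta(r)|\,dx.
\end{align*}
Here $\xi$ extends the normal and $\eta$ truncates the identity. We also write $D_t=\p_t+H\cdot\nabla$, where $H$ extends the mean curvature vector. These objects are defined in Subsection \ref{geo}. Our main result is the following.

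\begin{theorem}\label{main}
Assume \eqref{F}, {\rm(N1)} and {\rm(N2)}. Let $v$ be a solution of \eqref{limit} on $[0,T]$ which is smooth up to the boundary of each phase. Put
\[
\omega_\e=\Big(\frac{E_\e(0)}\e-\frac12\int_\O|\nabla v(\cdot,0)|^2\Big)^++\frac{B_\e(0)}\e+\|u_\e^{in}-v(\cdot,0)\|_{L^1},
\]
and suppose that $\|u^{in}_\e\|_{L^\infty}+\omega_\e\le C_1$. Then there is $C_2$, independent of $\e\in(0,1)$, such that
\begin{subequations}\label{rates}
\begin{align}
\sup_{t\in[0,T]}\int_\O\Big(|u_\e-v|^2+\min\{r^2,1\}|\nabla u_\e-\nabla v|^2\Big)dx&\le C_2(\omega_\e+\e),\label{rate1}\\
\int_0^T\!\!\int_\O|D_tu_\e-D_tv|^2\,dxdt&\le C_2(\omega_\e+\e),\\
\sup_{t\in[0,T]}\int_\O|\psi_\e-c_F\1_{\O_t^+}|\,dx&\le C_2\sqrt{\e(\omega_\e+\e)}.\label{rate3}
\end{align}
\end{subequations}
\end{theorem}

Thus the whole family converges to $v$ as soon as $\omega_\e\to0$. The data need not be close to a high-order approximate solution. If $\omega_\e=O(\e)$, then \eqref{rate1} and \eqref{rate3} are both of order $\e$, which is optimal (Remark \ref{sharp}).

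The next result needs neither nondegeneracy nor a smooth bulk flow. For truncated squared distances, parts (i)--(iii) are essentially \cite[Theorem 1.1]{Liu}. For the orthogonal group, part (iv) is due to \cite{W2}.

\begin{theorem}\label{weak}
Assume \eqref{F} and
\begin{equation}\label{prepared}
\e\|u_\e^{in}\|_{L^\infty}+E_\e(0)+B_\e(0)\le C_1\e.
\end{equation}
\begin{itemize}
\item[(i)] On $[0,T]$ we have $E_\e+B_\e\le C\e$ and $\|\psi_\e-c_F\1_{\O_t^+}\|_{L^1}\le C\e^{1/2}$.
\item[(ii)] Along a subsequence, $u_\e\to u$ in $C([0,T];L^2(\O))$, and weakly in $H^1$ away from the interface. The restrictions $u^\pm$ belong to $L^\infty(0,T;H^1(\O_t^\pm;\mm_\pm))$, have $\p_tu^\pm\in L^2(0,T;L^2(\O_t^\pm))$, and are weak solutions of \eqref{hmf} and \eqref{bc}.
\item[(iii)] For every $t$, $(u^+,u^-)\in\PP$ holds $\mathcal H^{d-1}$-a.e.\ on $\Sigma_t$.
\item[(iv)] Let $A$ be a skew-symmetric matrix with $F\circ\exp(sA)=F$ for all $s$. Then for every $\varphi\in C_c^\infty(\O\times(0,T))$,
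\begin{equation}\label{noether}
\int_0^T\!\!\int_{\O\setminus\Sigma_t}\Big(\varphi\,\p_tu\cdot Au+\sum_i\p_i\varphi\,\p_iu\cdot Au\Big)dxdt=0.
\end{equation}
\end{itemize}
\end{theorem}

If the vectors $(Am^+,Am^-)$ span $T_{(m^+,m^-)}\PP$ at every minimal pair, then \eqref{noether} is a weak form of \eqref{trans}. Admissible data for both theorems are provided by the following statement.

\begin{theorem}\label{init}
Assume \eqref{F}. Let $v_0^\pm\in C^\infty(\overline{\O_0^\pm};\mm_\pm)$ satisfy $v_0^-=\mathbf g$ on $\p\O$ and $(v_0^+,v_0^-)=\pi\circ\theta$ on $\Sigma_0$, where $\theta:\Sigma_0\to\R^n$ is smooth and takes values in $K$. Then there are uniformly bounded data for which $\omega_\e$, computed with $v(\cdot,0)=v_0$, is $O(\e)$.
\end{theorem}

When (N1) holds and $\pi$ is injective, the existence of $\theta$ is equivalent to \eqref{pair}.

The system \eqref{limit} makes sense as soon as $\PP$ is a manifold. One might therefore expect \eqref{trans} to hold under (N1) alone. This is false, already for the potentials of \cite{Liu}.

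\begin{theorem}\label{counter}
For every $d\ge2$ there exist a truncated squared distance $F$ on $\R^3$ satisfying \eqref{F} and {\rm(N1)}, a smooth solution $v$ of \eqref{limit} in a ball, a sequence $\e_k\downarrow0$, and uniformly bounded data with $\omega_{\e_k}\to0$, such that the following holds. The solutions $u_{\e_k}$ converge in $C([0,T];L^2(\O))$ to a map which is smooth up to the interface and violates \eqref{trans} everywhere on $\Sigma_t$, for all $t\in(0,T]$.
\end{theorem}

We do not treat singularities of $\Sigma_t$. We also do not decide whether, for nondegenerate connections without symmetry, \eqref{trans} holds weakly under \eqref{prepared} alone or after the bulk flow becomes singular.

Theorem \ref{main} comes from a Gr\"onwall estimate for a second modulated energy, which compares $E_\e/\e$ with the Dirichlet energy of $v$. Its algebra is that of weak--strong uniqueness proofs for manifold-valued equations, as in \cite{Str,DS}. The new difficulty is that the transition layer has width $\e$, while its position is known only up to $\sqrt\e$, and only in the mean. We place the layer along a Lipschitz graph and subtract it. We then test \eqref{GL} with a field made of Jacobi fields of the minimal connections. In general neither trace determines the other, so this field depends on the values of $u_\e$ on both sides of the graph. A folding of the two phases is also used in \cite{W3} for the limit system.

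Section \ref{pre} collects the preliminaries, and Section \ref{layer} analyzes the layer. The four theorems are proved in Sections \ref{secmain}--\ref{seccounter}. The modulated energy identity is derived in the appendix.

We write $X\ls Y$ if $X\le CY$ with $C$ independent of $\e$ and $t$, and $X\simeq Y$ if also $Y\ls X$. We use the following symbols.
\begin{itemize}
\item $\p$ is the gradient in the target, $\nabla$ is the gradient in $x$, and $\dot f=D_tf$.
\item $\|\cdot\|$ is the norm of $L^2(\O)$.
\item $f_\Sigma=(f^+,f^-)$ is the pair of traces of $f$ on $\Sigma_t$.
\item For a closed submanifold $M$ of a Euclidean space, $\varrho_M\in C_c^\infty$ equals $\frac12\dist^2(\cdot,M)$ near $M$, and $\Pi_M=I-\p^2\varrho_M$. On $M$, the matrix $\Pi_M$ is the orthogonal projection onto the tangent space.
\end{itemize}

\section{Preliminaries}\label{pre}

\subsection{Quasi-distance function}
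By \eqref{F}, $F\simeq\dd_\mm^2$ on bounded sets, and $F$ has a positive lower bound outside any neighborhood of $\mm$. Since $\dd_++\dd_-\ge c_F$, the sets $\{\dd_\pm<c_F/2\}$ are disjoint. Hence $\dd_F:\R^n\to[0,c_F]$ is locally Lipschitz and $|\p\dd_F|\le\sqrt{2F}$ a.e. It takes the values $0$ and $c_F$ exactly on $\mm_-$ and $\mm_+$. The next fact is familiar from the theory of the Agmon distance \cite{HS}.

\begin{lemma}\label{agmon}
There are $\tau_0\in(0,c_F/2)$ and $\lambda\in(0,1]$ such that $\dd_\pm$ is smooth near $\UU_\pm=\{\dd_\pm\le\tau_0\}$, where $|\p\dd_\pm|^2=2F$ and
\begin{equation}\label{expand}
\p\dd_\pm(m+N)=\sqrt{\p^2F(m)}\,N+O(|N|^2)\qquad(m\in\mm_\pm,\ N\perp T_m\mm_\pm).
\end{equation}
As $s\to\infty$, the flow of $-\p\dd_\pm$ on $\UU_\pm$ converges to a smooth retraction $\pi_\pm:\UU_\pm\to\mm_\pm$, at the rate $e^{-\lambda s}$ in every $C^k$.
\end{lemma}

\begin{proof}
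Take $\lambda\le1$ below all positive eigenvalues of $\sqrt{\p^2F}$ on $\mm$. Consider $c''=\p F(c)$ near the equilibrium $(c,c')=(m,0)$. The stable space of the linearization is $\{(N,-\sqrt{\p^2F(m)}N):N\perp T_m\mm\}$, and the other eigenvalues are nonnegative. For small $N$, the Lyapunov--Perron construction gives a unique small solution $c(s;m,N)$, $s\ge0$, with this stable component at $s=0$ and with $e^{\lambda s}(c-m,c')$ bounded. It depends smoothly on $(m,N)$ in that weighted norm, and
\[
c(0)=m+N+O(|N|^2),\qquad c'(0)=-\sqrt{\p^2F(m)}N+O(|N|^2).
\]
So $(m,N)\mapsto c(0)$ parametrizes a neighborhood of $\mm_\pm$. Define $\pi_\pm(c(0))=m$ and $U(c(0))=\int_0^\infty\frac12|c'|^2+F(c)$. The first variation formula gives $\p U(c(0))=-c'(0)$. By uniqueness, $c'=-\p U(c)$ for all $s\ge0$. Conservation of energy gives $|\p U|^2=2F$.

Therefore a curve from $\mm_\pm$ to $c(0)$ inside the neighborhood has weighted length at least $U(c(0))$, with equality for $c$. A curve which leaves the neighborhood has weighted length bounded below. Thus $\dd_\pm=U$ near $\mm_\pm$.
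\end{proof}

Fix $P\in C_c^\infty(\R^n;\R^n)$ with $P=\p\dd_F=\mp\p\dd_\pm$ on $\UU_\pm$. By \eqref{expand}, $|P|^2\simeq\dd_\pm\simeq\dd_\mm^2$ on $\UU_\pm$. For bounded $u$, the same expansion and Taylor's formula for $\p F$ give
\begin{gather}
|\Pi_\mm(u)P(u)|+|\Pi_\mm(u)\p F(u)|\ls\dd_\mm^2(u),\label{tang0}\\
|P(u)\cdot X|\ls|P(u)|\,|u-m|\,|X|\qquad(m\in\mm,\ X\in T_m\mm).\label{tang}
\end{gather}
Moreover, for small $\tau>0$,
\begin{equation}\label{mono}
\pm(u-u')\cdot(P(u)-P(u'))\le\tfrac\lambda4|u-u'|^2\qquad\text{if }\dd_\pm(u),\dd_\pm(u')\le\tau.
\end{equation}
Indeed, if $|u-u'|\le\tau^{1/4}$, then $\p^2\dd_\pm\ge-C\tau^{1/4}$ on the segment $[u,u']$. Otherwise $|P(u)|+|P(u')|\ls\tau^{1/2}\le\tau^{1/4}|u-u'|$.

\subsection{Minimal connections}
A minimal connection $\gamma$ solves $\gamma''=\p F(\gamma)$ with $|\gamma'|^2=2F(\gamma)$. It avoids $\mm$ by uniqueness for this ODE, and it is a minimizing geodesic of the metric $2F|du|^2$.

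On $\{\tau_0<\dd_\pm<c_F\}$, the function $\dd_\pm-\tau_0$ is the Riemannian distance to the smooth closed hypersurface $\p\UU_\pm$. An interior point of a minimizing geodesic issuing from a hypersurface does not belong to its cut locus. Hence $\dd_\pm$ are smooth near $\gamma(\R)$, and
\begin{equation}\label{flow}
\gamma'=\p\dd_-(\gamma)=-\p\dd_+(\gamma),\qquad(\dd_F\circ\gamma)'=2F(\gamma).
\end{equation}
In particular the midpoint determines $\gamma$, and $\theta^\pm$ exist by Lemma \ref{agmon}. For a curve $c$ put
\[
\kk[c]=\tfrac12|c'|^2+F(c)-(\dd_F\circ c)'\ge0.
\]

\begin{lemma}\label{oneD}
Let $\tau\in(0,\tau_0]$. There is $L=L(\tau)\ge1$ such that the following holds for curves with values in a fixed ball and with $\dd_F(c(0))=c_F/2$.
\begin{itemize}
\item[(i)] Let $c_j\in H^1(I_j)$, where the endpoints of $I_j$ tend to $\pm\infty$, and let $\int_{I_j}\kk[c_j]\to0$. Then a subsequence converges locally uniformly to some $\gamma_\theta$. For large $j$, $\dd_\pm(c_j(s))\le\tau$ whenever $\pm s\ge L$.
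\item[(ii)] Assume {\rm(N2)}. If $I$ contains a sufficiently long interval centered at $0$ and $\int_I\kk[c]$ is sufficiently small, then there are $\theta_*\in K$ and $|s_*|\le\frac12$ with
\[
\|c-\gamma_{\theta_*}(\cdot-s_*)\|_{H^1(-3L,3L)}^2\ls\int_{-3L}^{3L}\kk[c].
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) We have $\int\frac12|c_j'|^2+F(c_j)\le c_F+o(1)$. So a subsequence converges locally uniformly, and the limit $c$ has $\kk[c]=0$ by lower semicontinuity. Its energy is at most $c_F$, hence $\dd_\mm(c(s))\to0$ as $|s|\to\infty$. Since $\dd_F\circ c$ is nondecreasing and equals $c_F/2$ at $0$, the curve $c$ is a minimal connection.

By \eqref{flow} we can choose $L$ with $\dd_\pm(\gamma_\theta(\pm L))\le\tau/2$ for all $\theta\in K$. The last assertion now follows from $(\dd_F\circ c_j)'\ge-\kk[c_j]$.

(ii) By (i), $c$ is uniformly close on $[-3L,3L]$ to a minimal connection. So $\dd_\pm$ are smooth along this part of $c$. Using $|\p\dd_\pm|^2=2F$ and completing squares, we get
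\begin{align*}
\int_{-3L}^{3L}\kk[c]={}&(\dd_++\dd_--c_F)(c(0))\\
&+\frac12\int_{-3L}^0|c'-\p\dd_-(c)|^2+\frac12\int_0^{3L}|c'+\p\dd_+(c)|^2.
\end{align*}
Let $\gamma_{\theta_*}(-s_*)$ be a point of $\KK$ nearest to $c(0)$. Then $s_*$ is small, and (N2) bounds $|c(0)-\gamma_{\theta_*}(-s_*)|^2$ by a multiple of the first term on the right. Compare $c$ with the solution $\gamma_{\theta_*}(\cdot-s_*)$ of \eqref{flow} on each half interval. Gr\"onwall's lemma gives the claim.
\end{proof}

Part (i), applied to a minimizing sequence and to sequences of minimal connections, shows that $K$ is nonempty and compact. Define the tail
\[
\Gamma(\theta,s)=\gamma_\theta(s)-\theta^\pm\qquad(\pm s>0).
\]
The flows \eqref{flow} extend $\theta^\pm$ and $\Gamma$ smoothly to all $\theta$ near $K$. By Lemma \ref{agmon},
\begin{equation}\label{decay}
|\p_\theta^j\p_s^k\Gamma(\theta,s)|\le C_{j,k}e^{-\lambda|s|}\qquad(s\ne0).
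\end{equation}

\begin{remark}\label{examples}
The connections are nondegenerate in the following cases.

(a) Let $F$ be a truncated squared distance as in \cite{Liu}, and let $\ell=\dist(\mm_+,\mm_-)$. The minimal connections are the segments of length $\ell$ between the wells \cite{LPW}. Near $K$, the function $\dd_++\dd_--c_F$ is a positive multiple of $\dist(\cdot,\mm_+)+\dist(\cdot,\mm_-)-\ell$. So it suffices that $|m^+-m^-|$ be a Morse--Bott function on $\mm_+\times\mm_-$ along its minimum set.

(b) For a radial potential vanishing on two concentric spheres, $K$ is a sphere and $\KK$ is the open shell between the wells.

(c) Let $F(A)=\frac14|AA^{\mathsf T}-I|^2$ on $k\times k$ matrices. Let $\sigma_1\ge\dots\ge\sigma_{k-1}\ge|\sigma_k|$ be the singular values, with $\sigma_k$ carrying the sign of $\det A$. Put $G(\sigma)=2^{-1/2}\big|\int_\sigma^1|1-x^2|\,dx\big|$. Near $K$ we have $\dd_\pm=\sum_{i<k}G(\sigma_i)+G(\pm\sigma_k)$, since this function solves the eikonal equation a.e.\ and is the weighted length of a diagonal path. Thus $\dd_++\dd_--c_F=2\sum_{i<k}G(\sigma_i)$, which gives (N2). Here $K$ is the manifold of partial isometries of rank $k-1$, and $\pi$ is an embedding.
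\end{remark}

\subsection{Geometry of interfaces}\label{geo}
Fix $\delta>0$ so that $r$ is smooth on $\{|r|\le4\delta\}\subset\O$. Let $\phi:\R\to[0,1]$ be smooth, even and supported in $(-\delta,\delta)$, with $1-\phi(r)\simeq\min\{r^2,1\}$. Let $\eta$ be smooth, odd and nondecreasing, with $\eta(r)=r$ for $|r|\le\delta$ and $\eta'=0$ for $|r|\ge2\delta$. Let $\beta\in C_c^\infty((-2\delta,2\delta);[0,1])$ be even and equal to $1$ on $[-\delta,\delta]$.

Near $\Sigma_t$ we use the coordinates $x=y+r\nu(y)$, $y\in\Sigma_t$. A \emph{line} is a set $\{y\}\times(-2\delta,2\delta)$, and $\int\cdot\,dr$ denotes integration over a line. The volume element is $\jj\,dr\,dy$, with $\jj\simeq1$ and $\p_r\jj=\jj\,\Delta r$. We write $\nabla^\top$ for the part of $\nabla$ orthogonal to $\nu$.

Set $\xi=\phi(r)\nu$. Let $H$ be a smooth field supported in $\{|r|<4\delta\}$ such that $H=b\nu$ for $|r|\le3\delta$, where $b=-\Delta r(y,t)$. The MCF equation says that $D_tr=0$ for $|r|\le3\delta$. Consequently the flow of $H$ transports $\O_t^\pm$ and $\eta(r)$, and
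\begin{equation}\label{geom}
(\xi\cdot\nabla)H=0,\qquad D_t\xi_j=-\sum_i\xi_i\p_jH_i,\qquad\sigma:=\div\xi+H\cdot\xi=O(|\eta(r)|).
\end{equation}

\subsection{Modulated energy method}
We drop the index $\e$ from $u_\e$ and $\psi_\e$ when no confusion can arise. The solution is smooth for $t>0$ and continuous on $[0,T]$ with values in $H^1$. By \eqref{F} and the maximum principle for $|u|^2$, uniformly bounded data give uniformly bounded solutions.

Mollify $\dd_F$ with radial kernels. For fixed $\e$, let $p$ be a weak-star limit in $L^\infty(\O\times(0,T))$ of the gradients of these mollifications evaluated at $u$. Then, almost everywhere,
\[
|p|^2\le2F(u),\qquad\p_i\psi=p\cdot\p_iu,\qquad\p_t\psi=p\cdot\p_tu,\qquad p=P(u)\ \text{ if }u\in\UU_\pm.
\]
In particular \eqref{tang0} and \eqref{tang} hold with $p$ in place of $P(u)$. Define
\[
w=\nabla u-\e^{-1}p\otimes\xi,\qquad q=\e^{-2}\big(F(u)-\tfrac12|\xi|^2|p|^2\big),\qquad e_\e=\tfrac12|w|^2+q.
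\]
Then $E_\e=\e\int_\O e_\e$, and
\begin{equation}\label{q}
q\ge\e^{-2}(1-\phi^2)F(u)\gtrsim\e^{-2}\eta(r)^2\big(F(u)+|p|^2\big).
\end{equation}
For matrices with columns $w_i$ and $w_i'$ put
\[
S(w,w')=(\div H)\,w:w'-\sum_{i,j}(\p_iH_j+\p_jH_i)\,w_i\cdot w_j'.
\]
We need the computation of \cite{FLS,LL,Liu} in the following exact form, which is proved in the appendix.

\begin{prop}\label{identity}
For a.e.\ $t$,
\begin{align}
\frac d{dt}\int_\O e_\e&=\int_\O\Big(-|\dot u|^2+\dot u\cdot(wH+\e^{-1}\sigma p)+\tfrac12S(w,w)+q\div H\Big),\label{dE}\\
\frac d{dt}B_\e&=-\int_\O\eta(r)\,p\cdot\dot u+\int_\O|\psi-c_F\1_{\O_t^+}||\eta(r)|\div H.\label{dB}
\end{align}
\end{prop}

Under \eqref{prepared}, these identities together with \eqref{geom}, \eqref{q}, Young's inequality and Gr\"onwall's lemma give
\begin{equation}\label{first}
\sup_{t\in[0,T]}\Big(\int_\O e_\e+\frac{B_\e}\e\Big)+\int_0^T\|\dot u\|^2dt\ls1.
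\end{equation}
Splitting $\O$ at $|r|=\sqrt{B_\e}$, we also obtain
\begin{equation}\label{L1}
\|\psi-c_F\1_{\O_t^+}\|_{L^1}\ls\sqrt{B_\e}.
\end{equation}

Finally we record how a line is brought into the setting of Lemma \ref{oneD}. If $\mu=\int|\psi-c_F\1_{r>0}||\eta|\,dr$ is small, then by continuity $\psi=c_F/2$ at some $r_0$ with $|r_0|\ls\sqrt\mu$. Since $0\le\phi\le1$ and $\e^{-1}|\p_r\psi|\le\frac12|\p_ru|^2+\e^{-2}F(u)$, we have
\begin{equation}\label{slice}
\kk[c]\le2\e^2e_\e\qquad\text{for }c(s)=u(y,r_0+\e s).
\end{equation}
Inequality \eqref{slice} holds for any choice of $r_0$. Integrating it gives
\begin{equation}\label{line0}
\int\big(|\p_ru|^2+\e^{-2}F(u)\big)dr\ls\e^{-1}+\int e_\e\,dr.
\end{equation}

\section{Estimates of the transition layer}\label{layer}

In this section the hypotheses of Theorem \ref{main} hold, $\e$ is small, and $t>0$ is fixed outside a null set. Put
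\begin{gather*}
W=w-\nabla v,\qquad\fd=|W|^2+q+\e^{-1}|\psi-c_F\1_{\O_t^+}||\eta(r)|+|u-v|^2,\\
\DD=\e+\int_\O\fd,\qquad\DD_0=\e+\|u-v\|^2,\qquad\DD_*=\DD^{3/4}\DD_0^{1/4}.
\end{gather*}
The hypotheses imply \eqref{prepared}, with another constant. So \eqref{first} gives
\[
\sqrt{\e\DD}\le\sqrt{\DD_0\DD}\le\DD_*\le\DD\ls1.
\]
Let $\tilde w=\p_ru-\e^{-1}p=w\nu-\e^{-1}(1-\phi)p$. By \eqref{q}, on the lines we have
\begin{equation}\label{point}
|\tilde w-\p_rv|^2+|\nabla^\top u-\nabla^\top v|^2\ls\fd,\qquad e_\e\ls1+\fd.
\end{equation}

\subsection{Position of the layer}
By (N1) and \eqref{flow}, the map $(\theta,s)\mapsto\gamma_\theta(s)$ is a proper embedding of $K\times\R$ into $\R^n\setminus\mm$. Choose a smooth function $\chi_0$ such that $\chi_0=\1_{s>0}$ for $|s|\ge1$ and $\chi_0-\frac12$ is odd. There is a smooth map $(\chi,\Theta):\R^n\to\R\times\R^n$, equal to $(0,0)$ near $\mm_-$ and to $(1,0)$ near $\mm_+$, such that
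\[
\chi(\gamma_\theta(s))=\chi_0(s),\qquad\Theta(\gamma_\theta(s))=\chi_0'(s)\,\theta.
\]
Fix $\tau\ll\tau_0$ so that \eqref{mono} holds and $(\chi,\Theta)$ is constant on each of the sets $\{\dd_\pm\le\tau\}$. Let $L=L(\tau)$.

Functions of $\theta\in K$, such as $\gamma_\theta$, $\theta^\pm$ and $\Gamma$, are from now on extended to $\theta\in\R^n$ as follows. We compose them with the nearest point projection onto $K$, and multiply by a cut-off function equal to $1$ near $K$. Then \eqref{decay} persists, and $\gamma_\theta$ is a minimal connection for all $\theta$ near $K$.

\begin{lemma}\label{position}
There exist a set $G\subset\Sigma_t$, a function $a:\Sigma_t\to[\e,\infty)$, and Lipschitz maps $h:\Sigma_t\to\R$ and $\theta:\Sigma_t\to\R^n$ such that
\begin{gather}
\int_{\Sigma_t}a\ls\DD,\qquad\int\fd\,dr\le a,\qquad a\ge\e^{-1}\ \text{ off }G,\label{a}\\
|h|\le\frac1{2\|\beta'\|_\infty},\qquad|h|+|\nabla h|+\e|\nabla\theta|\ls\min\{1,\sqrt{\e a}\}.\label{h}
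\end{gather}
Put $s=(r-h(y))/\e$, $\gamma=\gamma_{\theta(y)}(s)$ and $\rho=u-\gamma$. For $y\in G$, the curve $\gamma$ is a minimal connection and
\begin{equation}\label{core}
\int_{|s|\le2L}\big(|\rho|^2+|\p_s\rho|^2\big)ds\ls\e a,\qquad\dd_\pm(u),\dd_\pm(\gamma)\le\tau\ \text{ for }\pm s\ge2L.
\end{equation}
\end{lemma}

We call the lines over $G$ \emph{good} and the others \emph{bad}.

\begin{proof}
Let $a_0=\e+\int\fd\,dr$ and
\[
h_0(y)=\int\big(\1_{r>0}-\chi(u)\big)dr,\qquad\theta_0(y)=\e^{-1}\int\Theta(u)\,dr.
\]
The derivatives of $\chi$ and $\Theta$ vanish near $\mm$. By \eqref{line0} and \eqref{point}, the part of a line on which they do not vanish at $u$ has length $\ell\ls\e(1+\e a_0)$. Using $a_0\ge\e$, we get
\[
|\nabla h_0|+\e|\nabla\theta_0|\ls\ell+\sqrt{\ell a_0}\ls\sqrt{\e a_0}+\e a_0.
\]

We use Lipschitz truncation in the following form (cf.\ \cite[Proposition A.1]{FJM}). A map $f\in W^{1,1}(\Sigma_t)$ agrees with a $C$-Lipschitz map outside a set of measure at most $C\int_{\{|\nabla f|>1\}}|\nabla f|$. Indeed, on each component of $\Sigma_t$, the map $f$ is $C$-Lipschitz on the set where the maximal function of $|\nabla f|$ is at most $2$. Applied to $(h_0,\e\theta_0)$, this gives a $C$-Lipschitz map $(h_1,\e\theta)$ which differs from it on a set of measure $\ls\e\int a_0\ls\e\DD$.

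Let $h$ be $h_1$ truncated at the height in \eqref{h}. With a small constant $\epsilon_*$, set
\[
G=\{\e a_0\le\epsilon_*\}\cap\{(h_1,\theta)=(h_0,\theta_0)\},\qquad a=a_0+\e^{-1}\1_{\Sigma_t\setminus G}.
\]
Then \eqref{a} holds. So does \eqref{h}, except for the bound $|h|\ls\sqrt{\e a}$ on $G$, which is proved next.

Let $y\in G$. Choose $r_0$ and $c$ as in \eqref{slice}, with $|r_0|\ls\sqrt{\e a}$. By \eqref{point},
\[
\int\kk[c]\,ds\ls\e+\epsilon_*,\qquad\int_{-3L}^{3L}\kk[c]\,ds\ls\e^2+\e a\ls\e a.
\]
Lemma \ref{oneD} gives $(\theta_*,s_*)$ such that $c$ is within $C\sqrt{\e a}$ of $\gamma_{\theta_*}(\cdot-s_*)$ in $H^1(-3L,3L)$. Outside this interval, $(\chi,\Theta)$ takes the same values on the two curves. For the second curve, the integrals defining $h_0$ and $\theta_0$ equal $r_0+\e s_*$ and $\theta_*$. Hence
\[
\e^{-1}|h_0-r_0-\e s_*|+|\theta_0-\theta_*|\ls\sqrt{\e a}.
\]
For small $\epsilon_*$ it follows that $h=h_0$, that $|h|\ls\sqrt{\e a}$, and that $\theta$ is near $K$. Replacing $(r_0+\e s_*,\theta_*)$ by $(h,\theta)$ yields \eqref{core}.
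\end{proof}

\subsection{Removal of the layer}
Define
\[
\bar u=u-\beta(r)\,\Gamma(\theta(y),s).
\]
This map jumps across the graph $\{s=0\}$, and its gradient is taken on each side. Since $|h|\le\delta/2$, we have $|s|\ge\delta/(2\e)$ wherever $\beta\ne1$. So the factor $\beta$ in front of a tail only produces terms with a coefficient $O(e^{-c/\e})$. The same is true of boundary terms at $r=\pm2\delta$ which involve a tail. These are absorbed in all estimates below, and we do not display them. With this convention $\bar u=\theta^\pm+\rho$ for $\pm s>0$.

We say that a function on a line is \emph{controlled} if its square has integral $\ls a$ with respect to $dr$. A \emph{layer term} is a function bounded by
\[
Ce^{-\lambda|s|/2}\big(\sqrt{a/\e}+|f|\big)\qquad\text{with $f$ controlled}.
\]
Note that $\sqrt{a/\e}\ge1$. A layer term $\ell$ is controlled, and for controlled $f$,
\begin{equation}\label{lt}
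\int|\ell|\,dr\ls\sqrt{\e a}\le a,\qquad\int|\ell|(1+|f|)\,dr\ls a.
\end{equation}

\begin{lemma}\label{removal}
Let $\EE=w-\nabla\bar u+\e^{-1}P(\bar u)\otimes\xi$. On almost every line the functions $\e^{-1}\dd_\mm(\bar u)$, $\EE$ and $\nabla\bar u-\nabla v$ are controlled, and
\begin{equation}\label{rho}
|\rho|\ls\sqrt{\e a}\,(1+|s|).
\end{equation}
Moreover,
\begin{equation}\label{global}
\e^{-2}\|\dd_\mm(\bar u)\|^2+\|\nabla\bar u-\nabla v\|^2\ls\DD,\qquad\|\EE\|_{L^1}\ls\sqrt{\e\DD}.
\end{equation}
\end{lemma}

\begin{proof}
Writing $\gamma'=\p_s\gamma$, we have
\begin{equation}\label{EE}
\EE=\nabla^\top\Gamma+\e^{-1}(1-\phi)\gamma'\otimes\nu-\EE_1\otimes\xi,\qquad\EE_1=\e^{-1}\big(p-\gamma'-P(\bar u)\big).
\end{equation}
By \eqref{h}, $|r|\ls\sqrt{\e a}(1+|s|)$. Together with \eqref{decay} and \eqref{h}, this shows that the first two summands of $\EE$ are layer terms. On a bad line, \eqref{line0} and $a\ge\e^{-1}$ show that $\e^{-1}\dd_\mm(\bar u)$ and $\EE_1$ are controlled, and \eqref{rho} is trivial.

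Now consider a good line. For $|s|\le2L$ we have $\dd_\mm(\bar u)\le|\rho|$ and $\EE_1=\p_r\rho-\tilde w-\e^{-1}P(\bar u)$. Both $\e^{-1}\dd_\mm(\bar u)$ and $\EE_1$ are controlled there, by \eqref{point} and \eqref{core}.

We treat $s\ge2L$; the other end is symmetric. There
\[
\p_s\rho=\e\tilde w+P(u)-P(\gamma).
\]
By \eqref{mono}, $\p_s|\rho|\le\frac\lambda4|\rho|+\e|\tilde w|$. Also $|\rho|\ls\sqrt{\e a}$ at $s=2L$, and $\e\int_{2L}e^{-\lambda s/4}|\tilde w|\,ds\ls\sqrt{\e a}$. Hence $|\rho|\ls e^{\lambda s/4}\sqrt{\e a}$.

The derivative of $P(\gamma+\rho)-P(\gamma)$ with respect to $\gamma$ is $O(|\rho|)$, and its value at $\gamma=\theta^+$ is $P(\bar u)$. Therefore $|\EE_1|\ls\e^{-1}e^{-\lambda s}|\rho|$. We conclude that $\EE_1$ and $\EE$ are layer terms on good lines.

Since $\tau\ll\tau_0$, we have $\bar u\in\UU_+$ for $s\ge2L$. Multiply the identity $\p_r\bar u=\tilde w+\e^{-1}P(\bar u)+\EE_1$ by $\e^{-1}\p\dd_+(\bar u)=-\e^{-1}P(\bar u)$ and integrate. This gives
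\[
\e^{-2}\int_{s\ge2L}|P(\bar u)|^2dr\le\e^{-1}\dd_+(\bar u)\big|_{s=2L}+\e^{-1}\int_{s\ge2L}|P(\bar u)\cdot(\tilde w+\EE_1)|\,dr.
\]
The first term on the right is $\ls a$. As $\p_rv$ is tangent to $\mm$ at $v$, \eqref{tang} and \eqref{point} give
\[
|P(\bar u)\cdot\tilde w|\ls|P(\bar u)|\big(\sqrt\fd+|\bar u-v|\big)\ls|P(\bar u)|\big(\sqrt\fd+|\Gamma|\big).
\]
By Young's inequality, $\e^{-1}|P(\bar u)|\simeq\e^{-1}\dd_\mm(\bar u)$ is controlled.

It follows that $\nabla\bar u-\nabla v=W-\EE+\e^{-1}P(\bar u)\otimes\xi$ is controlled on good and bad lines. Integrating $\p_r\rho=\p_r\bar u$ from $s=0$ gives \eqref{rho} on good lines.

For $|r|\ge2\delta$ we have $\bar u=u$, $\EE=0$ and $q=\e^{-2}F(u)$. So \eqref{global} follows by integration over $\Sigma_t$. For the $L^1$ bound we use \eqref{lt} on good lines, and $\int|\EE|\,dr\ls\sqrt a\le\sqrt\e\,a$ on bad lines.
\end{proof}

We now move the jump back to $\Sigma_t$. The map $\Xi(y,r)=(y,r+\beta(r)h(y))$, extended by the identity, is uniformly bi-Lipschitz. Put
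\[
\hat u=\bar u\circ\Xi,\qquad z=\hat u-v.
\]
Then $z\in H^1(\O\setminus\Sigma_t)$ is uniformly bounded and vanishes on $\p\O$.

\begin{prop}\label{zprop}
We have $\|z\|_{H^1}^2\ls\DD$, $\|u-\hat u\|_{L^1}\ls\DD_*$, and
\begin{equation}\label{zsmall}
\int_\O\big(|z|^2+\dd_\mm(\hat u)\big)+\int_{\Sigma_t}\big(|z_\Sigma|^2+\dist(\hat u_\Sigma,\PP)\big)\ls\DD_*.
\end{equation}
If $M$ is a matrix field which is bounded in $C^1$ on each phase, and whose columns are tangent to $\mm$ at $v$, then
\begin{equation}\label{WM}
\Big|\int_\O(W-\nabla z):M\Big|\ls\DD_*.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{h}, $\|h\|_{L^2(\Sigma_t)}+\|\nabla\Xi-I\|\ls\sqrt{\e\DD}$. Let $f$ be bounded, and suppose that its total variation along the lines is bounded in $L^2(\Sigma_t)$. Since $\Xi$ moves points along the lines by at most $|h|$,
\begin{equation}\label{shift}
\|f\circ\Xi^{\pm1}-f\|_{L^1}+\|f\circ\Xi^{\pm1}-f\|^2\ls\sqrt{\e\DD}.
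\end{equation}
This applies to $\bar u$, $\nabla v$ and $M$.

As $\|u-\bar u\|_{L^1}\ls\e$, we get $\|u-\hat u\|_{L^1}\ls\sqrt{\e\DD}$ and $\|z\|^2\ls\sqrt{\DD_0\DD}$. The chain rule, \eqref{global} and \eqref{shift} give $\|\nabla z\|^2\ls\DD$. By the trace inequality,
\[
\int_{\Sigma_t}|z_\Sigma|^2\ls\|z\|\,\|z\|_{H^1}\ls\DD_*.
\]
On good lines $\hat u_\Sigma=\pi(\theta)+(\rho,\rho)|_{s=0}$. So $\dist(\hat u_\Sigma,\PP)\ls\sqrt{\e a}$, and this bound is trivial on bad lines. Together with \eqref{global}, this proves \eqref{zsmall}.

By \eqref{tang} and \eqref{global},
\[
\Big|\int_\O(w-\nabla\bar u):M\Big|\ls\|\EE\|_{L^1}+\e^{-1}\|P(\bar u)\|\,\|\bar u-v\|\ls\sqrt{\DD_0\DD}.
\]
A change of variables gives
\begin{align*}
\Big|\int_\O(\nabla\bar u-\nabla\hat u):M\Big|&\ls\int_\O(1+|\nabla z|)\big(|\nabla\Xi-I|+|M\circ\Xi-M|\big)\\
&\ls\sqrt{\e\DD}+\sqrt\DD\,(\e\DD)^{1/4}\ls\DD_*.
\end{align*}
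These two estimates imply \eqref{WM}.
\end{proof}

\subsection{An approximate transmission condition}
The next proposition says that $\hat u$ nearly satisfies the weak form of \eqref{limit}, for one test field close to $\dot v$. Note that $\dot v\in T_v\mm$, $\dot v_\Sigma\in T_{v_\Sigma}\PP$, and $\dot v=0$ on $\p\O$.

\begin{prop}\label{test}
There is a uniformly bounded $\Psi\in H^1(\O\setminus\Sigma_t)$, vanishing on $\p\O$ and with $\|\Psi\|_{H^1}^2\ls\DD$, such that $\hat\Phi=\dot v+\Psi$ satisfies
\begin{gather}
|(I-\Pi_\mm(\hat u))\hat\Phi|\ls\dd_\mm(\hat u),\qquad|(I-\Pi_\PP(\hat u_\Sigma))\hat\Phi_\Sigma|\ls\dist(\hat u_\Sigma,\PP),\label{adm}\\
\Big|\int_\O\Big((\dot u-\nabla\hat u\,H)\cdot\hat\Phi+\nabla\hat u:\nabla\hat\Phi\Big)\Big|\ls\DD+\sqrt\DD\,\|\dot u-\dot v\|.\label{consist}
\end{gather}
\end{prop}

\begin{proof}
\emph{Step 1: The field in the bulk.} For $0<r<2\delta$ let $U(y,r)=(\hat u(y,r),\hat u(y,-r))$, and define $V$ from $v$ in the same way. Define $\zeta$ by
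\[
\big(\zeta(y,r),\zeta(y,-r)\big)=\beta(r)\big(\Pi_\PP(U)-\Pi_\PP(V)\big)\dot v_\Sigma(y),
\]
with $\zeta=0$ for $|r|\ge2\delta$. Put $\hat\Phi=\Pi_\mm(\hat u)(\dot v+\zeta)$. Then
\[
\Psi=(\Pi_\mm(\hat u)-\Pi_\mm(v))\dot v+\Pi_\mm(\hat u)\zeta.
\]
This is a smooth function of the position, of $z$ and of the reflection of $z$, and it vanishes when the last two do. Hence $\|\Psi\|_{H^1}\ls\|z\|_{H^1}$. The trace of $\hat\Phi$ is
\begin{equation}\label{tracePhi}
\hat\Phi_\Sigma=X(\hat u_\Sigma)\dot v_\Sigma,\qquad X(U)=\big(\Pi_\mm(U^+)\oplus\Pi_\mm(U^-)\big)\Pi_\PP(U).
\end{equation}
Since $X=\Pi_\PP$ on $\PP$, we obtain \eqref{adm}.

Let $\bar\Phi=\hat\Phi\circ\Xi^{-1}$. We add $\int|\nabla\Psi|^2dr$ to $a$, which preserves all previous estimates. Then $|\nabla\bar u|+|\nabla\bar\Phi|\ls1+f$ with $f$ controlled.

\emph{Step 2: The field in the layer.} For $\theta\in K$ and $y\in\Sigma_t$, let $\theta'\in T_\theta K$ be the shortest vector with $d\pi(\theta')=\Pi_\PP(\pi(\theta))\dot v_\Sigma(y)$. By (N1) it exists and depends smoothly on $(\theta,y)$. The Jacobi field $J(s)=\p_\theta\gamma_\theta(s)\theta'$ has limits $J^\pm$ at $\pm\infty$, and
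\begin{equation}\label{jacobi}
J''=\p^2F(\gamma_\theta)J,\qquad(J^+,J^-)=\Pi_\PP(\pi(\theta))\dot v_\Sigma.
\end{equation}
The tail $J-J^\pm$ obeys bounds of the form \eqref{decay}.

We extend $J$ to $\theta\in\R^n$ as before, and evaluate it at $\theta(y)$ and $s=(r-h)/\e$. For $\pm s>0$ put
\[
\varphi_0=\bar\Phi-J^\pm,\qquad\varphi=(1-e^{-|s|})\varphi_0,\qquad\Phi=\bar\Phi+\beta(r)\big(J-J^\pm-e^{-|s|}\varphi_0\big).
\]
Where $\beta=1$ we have $\Phi=J+\varphi$, which does not jump at $s=0$. So $\Phi\in H^1_0\cap L^\infty(\O)$.

On good lines, \eqref{tracePhi} and \eqref{jacobi} give $|\varphi_0|\ls|\rho|\ls\sqrt{\e a}$ at $s=0^\pm$. Integrating $\p_r\varphi_0=\p_r\bar\Phi$, we find
\begin{equation}\label{phi0}
|\varphi|\le|\varphi_0|\ls\sqrt{\e a}\,(1+|s|).
\end{equation}
This is trivial on bad lines. From \eqref{decay}, \eqref{h} and \eqref{phi0} we see that
\begin{equation}\label{lts}
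\nabla^\top(u-\bar u),\quad\nabla^\top(\Phi-\bar\Phi),\quad\Phi-\bar\Phi,\quad\p_r\varphi-\p_r\bar\Phi\qquad\text{are layer terms}.
\end{equation}

\emph{Step 3: Cancellation of the singular terms.} Define
\begin{align*}
\mathcal I&=\nabla u:\nabla\Phi-(\nabla u\,H)\cdot\Phi+\e^{-2}\p F(u)\cdot\Phi,\\
\bar{\mathcal I}&=\nabla\bar u:\nabla\bar\Phi-(\nabla\bar u\,H)\cdot\bar\Phi+\e^{-2}\p F(\bar u)\cdot\bar\Phi.
\end{align*}
They coincide for $|r|\ge2\delta$. We claim that on almost every line
\begin{equation}\label{claim}
\Big|\int(\mathcal I-\bar{\mathcal I})\,\jj\,dr\Big|\ls a.
\end{equation}
Write $\p_ru\cdot\p_r\Phi=\p_r\gamma\cdot\p_r\Phi+\p_r\rho\cdot\p_rJ+\p_r\bar u\cdot\p_r\varphi$. By \eqref{lts} and \eqref{lt}, it suffices to estimate the integral against $\jj\,dr$ of
\begin{equation}\label{rest}
\p_r\gamma\cdot\p_r\Phi+\p_r\rho\cdot\p_rJ-b\,\p_r\gamma\cdot\Phi+\e^{-2}\big(\p F(u)\cdot\Phi-\p F(\bar u)\cdot\bar\Phi\big).
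\end{equation}
On a bad line, $\p_r\gamma$ and $\p_rJ$ are layer terms. The last summand is $O(\e^{-2}e^{-\lambda|s|})$, so its integral is $\ls\e^{-1}\le a$. This gives \eqref{claim}.

On a good line, $\rho$ and $\Phi$ are continuous at $s=0$. We integrate the first two summands by parts, using $\gamma''=\p F(\gamma)$ and \eqref{jacobi}. Then \eqref{rest} is replaced by
\[
-(\Delta r+b)\,\p_r\gamma\cdot\Phi-\Delta r\,\p_rJ\cdot\rho+\e^{-2}\big(Q(\gamma,J)-\p F(\bar u)\cdot\bar\Phi\big),
\]
where
\[
Q(\gamma,J)=\big(\p F(\gamma+\rho)-\p F(\gamma)\big)\cdot(J+\varphi)-\p^2F(\gamma)J\cdot\rho.
\]
The first two terms are layer terms, because $\Delta r+b=O(|r|)$ and by \eqref{rho}.

For fixed $(\rho,\varphi)$, the derivative of $Q$ with respect to $(\gamma,J)$ is $O(|\rho|^2+|\rho||\varphi|)$. Since $J^\pm$ is tangent to $\mm$, we have $\p^2F(\theta^\pm)J^\pm=0$. Hence
\[
Q(\theta^\pm,J^\pm)=\p F(\bar u)\cdot(J^\pm+\varphi)=\p F(\bar u)\cdot\bar\Phi+O\big(e^{-|s|}|\rho||\varphi_0|\big).
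\]
By \eqref{rho} and \eqref{phi0}, it follows that
\[
\e^{-2}|Q(\gamma,J)-\p F(\bar u)\cdot\bar\Phi|\ls\e^{-1}a\,(1+s^2)e^{-\lambda|s|}.
\]
The integral of the right side is $\ls a$, and \eqref{claim} is proved.

\emph{Step 4: Conclusion.} Testing \eqref{GL} with $\Phi$ gives $\int_\O(\dot u\cdot\Phi+\mathcal I)=0$. The field $\bar\Phi$ is the symmetric matrix $\Pi_\mm(\bar u)$ applied to a bounded vector. So \eqref{tang0} and \eqref{global} give $\e^{-2}\int_\O|\p F(\bar u)\cdot\bar\Phi|\ls\DD$. By \eqref{claim},
\[
\int_\O\Big(\dot u\cdot\Phi+\nabla\bar u:\nabla\bar\Phi-(\nabla\bar u\,H)\cdot\bar\Phi\Big)=O(\DD).
\]
In the last two terms, the change of variables $\Xi$ replaces $(\bar u,\bar\Phi)$ by $(\hat u,\hat\Phi)$. The error is at most
\[
C\int_\O\big(|\nabla\Xi-I|+|\Xi-x|\big)(1+|\nabla z|)(1+|\nabla\Psi|)\ls\DD.
\]
Finally, \eqref{shift} applies to $\hat\Phi$, and $|\Phi-\bar\Phi|\ls e^{-\lambda|s|}$. Thus $\|\Phi-\hat\Phi\|_{L^1}+\|\Phi-\hat\Phi\|^2\ls\DD$. Since $\dot v$ is bounded,
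\[
\Big|\int_\O\dot u\cdot(\Phi-\hat\Phi)\Big|\ls\DD+\sqrt\DD\,\|\dot u-\dot v\|.
\]
This proves \eqref{consist}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}

We begin with a consequence of the symmetry of the second fundamental form.

\begin{lemma}\label{sff}
Let $M$ be a closed submanifold. Let $m(t)\in M$ and $N(t)\perp T_{m(t)}M$ be bounded in $C^1$, and let $z,\Psi$ be bounded vectors. Then
\begin{align*}
|N\cdot z|+|\dot N\cdot z+N\cdot\Psi|\ls{}&|z|^2+|z||\Psi|+\dist(m+z,M)\\
&+|(I-\Pi_M(m+z))(\dot m+\Psi)|.
\end{align*}
For $|N\cdot z|$ alone, the terms involving $\Psi$ may be omitted.
\end{lemma}

\begin{proof}
Let $A=\p^2\varrho_M$. Expanding $\p\varrho_M(m+z)$ gives $|A(m)z|\ls|z|^2+\dist(m+z,M)$. As $N=A(m)N$, this bounds $N\cdot z$. Differentiating $N=A(m)N$, and using $A(m)\dot m=0$, we obtain
\begin{align*}
\dot N\cdot z&=\p^3\varrho_M(m)[\dot m,N,z]+\dot N\cdot A(m)z,\\
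N\cdot A(m+z)(\dot m+\Psi)&=\p^3\varrho_M(m)[z,\dot m,N]+N\cdot\Psi+O(|z|^2+|z||\Psi|).
\end{align*}
The two cubic terms are equal, and the claim follows by subtraction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{q} and \eqref{first} we may assume that $\e$ is small. With a large constant $\kappa$, define
\[
\RR(t)=\int_\O\Big(e_\e-\frac12|\nabla v|^2+(u-v)\cdot\p_tv\Big)+\frac{B_\e}\e+\kappa\DD_0.
\]
This function is continuous on $[0,T]$ and locally absolutely continuous on $(0,T]$, and $\RR(0)\ls\omega_\e+\e$.

For $\varphi\in H^1(\O\setminus\Sigma_t)$ vanishing on $\p\O$, put
\begin{equation}\label{Lambda}
\Lambda(\varphi)=\int_\O\big(\p_tv\cdot\varphi+\nabla v:\nabla\varphi\big)=\int_\O N\cdot\varphi+\int_{\Sigma_t}\mathcal N\cdot\varphi_\Sigma.
\end{equation}
Here $N=\p_tv-\Delta v$ and $\mathcal N=(-\p_\nu v^+,\p_\nu v^-)$. By \eqref{hmf} and \eqref{trans}, $N$ is normal to $\mm$ and $\mathcal N$ is normal to $\PP$. In particular $\Lambda(\dot v)=0$.

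\emph{Step 1: Coercivity.} We have $e_\e-\frac12|\nabla v|^2=\frac12|W|^2+q+W:\nabla v$. By Proposition \ref{zprop} and Lemma \ref{sff},
\[
\int_\O\big(W:\nabla v+(u-v)\cdot\p_tv\big)=\Lambda(z)+O(\DD_*)=O(\DD_*).
\]
Young's inequality gives $C\DD_*\le\frac14\DD+C'\DD_0$. So we can fix $\kappa$ such that
\begin{equation}\label{coercive}
\tfrac14\DD\le\RR\qquad\text{for a.e. }t.
\end{equation}

\emph{Step 2: The time derivative.} Let $Y=\dot u-\dot v$. We write $\approx$ for equality up to $O(\DD+\sqrt\DD\|Y\|)$. By \eqref{tang} and \eqref{q},
\[
\e^{-1}|\eta(r)\,p\cdot\dot u|\ls\sqrt q\,(|Y|+|u-v|).
\]
Hence $\e^{-1}\frac d{dt}B_\e\approx0$, and the terms containing $\sigma$ and $q$ in \eqref{dE} are $\approx0$. Clearly $\frac d{dt}\DD_0\approx0$. The transport formula and $\Lambda(\dot v)=0$ give
\begin{align*}
\frac d{dt}\int_\O\frac12|\nabla v|^2&=\int_\O\Big(-|\dot v|^2+\dot v\cdot\nabla v\,H+\frac12S(\nabla v,\nabla v)\Big),\\
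\frac d{dt}\int_\O(u-v)\cdot\p_tv&=\int_\O\big(Y\cdot\p_tv+(u-v)\cdot Z\big),
\end{align*}
where $Z=D_t\p_tv+\p_tv\div H$. Combine these with \eqref{dE}, inserting $\dot u=\dot v+Y$, $w=\nabla v+W$ and $\p_tv+\nabla v\,H=\dot v$. We find
\[
\frac{d\RR}{dt}+\|Y\|^2\approx\int_\O\Big(-Y\cdot\dot v+\dot v\cdot WH+S(\nabla v,W)+(u-v)\cdot Z\Big).
\]
The matrices paired with $W$ have columns tangent to $\mm$ at $v$. By Proposition \ref{zprop} we may therefore replace $W$ by $\nabla z$, and $u-v$ by $z$.

Next, expand \eqref{consist} with $\hat u=v+z$ and $\hat\Phi=\dot v+\Psi$. The products of $Y$ or $\nabla z$ with $\Psi$, and of $\nabla z$ with $\nabla\Psi$, are $\approx0$. Since $\Lambda(\dot v)=0$, we get
\[
\int_\O\big(-Y\cdot\dot v+\dot v\cdot\nabla z\,H\big)\approx\Lambda(\Psi)+\int_\O\nabla\dot v:\nabla z.
\]
Consequently
\begin{equation}\label{dR}
\frac{d\RR}{dt}+\|Y\|^2\approx\Lambda(\Psi)+\Lambda'(z),
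\end{equation}
where
\[
\Lambda'(z)=\int_\O\big(\nabla\dot v:\nabla z+S(\nabla v,\nabla z)+Z\cdot z\big).
\]

\emph{Step 3: Cancellation of the linear terms.} Differentiate both expressions in \eqref{Lambda} in time, for a function $\varphi$ transported by $H$. This yields
\[
\Lambda'(\varphi)=\int_\O(\dot N+N\div H)\cdot\varphi+\int_{\Sigma_t}(\dot{\mathcal N}+\mathcal N\div_{\Sigma_t}H)\cdot\varphi_\Sigma.
\]
At a given time $\varphi$ is arbitrary, so we can take $\varphi=z$. Apply Lemma \ref{sff} with $M=\mm$ in $\O$ and with $M=\PP$ on $\Sigma_t$. By \eqref{zsmall}, \eqref{adm} and the trace inequality,
\[
|\Lambda(\Psi)+\Lambda'(z)|\ls\DD_*+\|\Psi\|_{H^1}^2\ls\DD.
\]

Now \eqref{dR} and \eqref{coercive} give $\frac d{dt}\RR+\frac12\|Y\|^2\le C\RR$. Hence
\[
\operatorname*{ess\,sup}_{t\in[0,T]}\DD+\int_0^T\|Y\|^2dt\ls\omega_\e+\e.
\]
By \eqref{q}, $\min\{r^2,1\}|\nabla u-\nabla v|^2\ls|W|^2+q$. Together with \eqref{L1} and continuity in time, this proves \eqref{rates}.
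\end{proof}

\begin{remark}\label{sharp}
The bad lines have measure $O(\e)$. On a good line, \eqref{core} keeps $u$ at a fixed distance from $\mm$ for $|s|\le1$. So the integrals in \eqref{rate1} and \eqref{rate3} are bounded below by $c\e$.
\end{remark}

\section{Proof of Theorem \ref{weak}}\label{secweak}

Part (i) consists of \eqref{first} and \eqref{L1}.

\begin{proof}[Proof of {\rm(ii)}]
Let $e^0_\e=\frac12|\nabla u_\e|^2+\e^{-2}F(u_\e)$. By \eqref{q}, $\eta(r)^2e_\e^0\ls e_\e$. So on each set $\{|r|\ge\ell\}$, $\ell>0$, \eqref{first} bounds $e^0_\e$ in $L^\infty_tL^1_x$ and $\p_tu_\e$ in $L^2$. As $u_\e$ is uniformly bounded, the Aubin--Lions lemma and a diagonal argument give the stated convergence, and \eqref{bc} is preserved. By (i), $u^\pm$ takes values in $\mm_\pm$.

The fields $\Pi_\mm(u_\e)w$ are bounded in $L^\infty(0,T;L^2(\O))$. By \eqref{tang0} they differ from $\Pi_\mm(u_\e)\nabla u_\e$ by $O(\e^{-1}F(u_\e))$. Away from the interface this difference tends to zero in $L^1$, so their weak limit is $\nabla u$. Hence $\nabla u^\pm\in L^\infty_tL^2_x$ up to the interface. Since $D_tu^\pm\in L^2$ by \eqref{first}, also $\p_tu^\pm\in L^2$.

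Equation \eqref{hmf} follows from the argument of Chen--Struwe \cite{CS}, applied in cylinders away from the interface. They show that solutions of \eqref{GL} with the above bounds converge weakly to a weak harmonic heat flow, when $F$ is a truncated squared distance. Their small-energy estimate uses two facts. One is the monotonicity formula, which holds for every $F\ge0$. The other is a Bochner inequality, which we now verify under \eqref{F}. We have
\[
(\p_t-\Delta)e^0_\e=-|\nabla^2u_\e|^2-\e^{-4}|\p F(u_\e)|^2-2\e^{-2}\sum_i\p^2F(u_\e)\p_iu_\e\cdot\p_iu_\e.
\]
Near $\mm$, $\p^2F\ge-C\dd_\mm\ge-C|\p F|$. Elsewhere $\e^{-2}\ls e^0_\e$. In both cases
\begin{equation}\label{bochner}
(\p_t-\Delta)e^0_\e+\tfrac12\e^{-4}|\p F(u_\e)|^2\le C(e^0_\e)^2.
\end{equation}
Thus, as in \cite{CS}, along a subsequence $e^0_\e$ is locally bounded outside a closed set of locally finite $d$-dimensional parabolic Hausdorff measure. There \eqref{bochner} bounds $\e^{-2}\p F(u_\e)$ in $L^2_{loc}$, and its tangential part tends to zero by \eqref{tang0}. So \eqref{hmf} holds outside that set. The cut-off argument of \cite{CS}, which involves only the limit map, removes the set.
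\end{proof}

\begin{proof}[Proof of {\rm(iii)}]
Fix $t$. By \eqref{first} and Fatou's lemma, for a.e.\ $y\in\Sigma_t$ there is a subsequence along which $u_\e(y,\cdot)\to u(y,\cdot)$ a.e.\ and
\[
\int\big(e_\e+\e^{-1}|\psi_\e-c_F\1_{r>0}||\eta|\big)dr\le C(y).
\]
Choose $r_\e\to0$ with $\psi_\e(y,r_\e)=c_F/2$. By \eqref{slice} and Lemma \ref{oneD}(i), a subsequence of the curves $c_\e(s)=u_\e(y,r_\e+\e s)$ converges locally uniformly to some $\gamma_\theta$. Moreover $c_\e(s)\in\UU_\pm$ for $\pm s\ge L$.

In $\UU_\pm$ we have $\kk[c_\e]=\frac12|c_\e'-P(c_\e)|^2$, and $\pi_\pm$ is constant along the integral curves of $P$. Therefore $|\p_r\pi_\pm(u_\e)|^2\ls e_\e$ there. For fixed $r$ with $\pm r>0$ and small $\e$, it follows that
\[
|\pi_\pm(u_\e(y,r))-\pi_\pm(c_\e(\pm L))|\le C(y)|r-r_\e|^{1/2}.
\]
In the limit, $|u^\pm(y,r)-\theta^\pm|\le C(y)|r|^{1/2}$. So the pair of traces at $y$ is $\pi(\theta)\in\PP$.
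\end{proof}

\begin{proof}[Proof of {\rm(iv)}]
The idea is that of \cite{W2}. Since $\p F(u)\cdot Au=0$ and $A$ is skew-symmetric,
\[
\p_tu_\e\cdot Au_\e=\sum_i\p_i(\p_iu_\e\cdot Au_\e).
\]
The function $\dd_F$ and its radial mollifications are invariant under $\exp(sA)$, so $p\cdot Au_\e=0$. Hence
\[
\p_iu_\e\cdot Au_\e=w_i\cdot Au_\e,\qquad\p_tu_\e\cdot Au_\e=(\dot u_\e-wH)\cdot Au_\e.
\]
By \eqref{first} these functions are bounded in $L^2(\O\times(0,T))$. Their weak limits are identified away from the interface by (ii). This gives \eqref{noether}.
\end{proof}

\section{Proof of Theorem \ref{init}: construction of initial data}

Let $s=r/\e$ and
\begin{equation}\label{data}
u_\e^{in}=v_0+\beta(r)\,\Gamma(\theta(y),s).
\end{equation}
We again omit the exponentially small terms caused by $\beta$. On a line, $u_\e^{in}=\gamma+\rho$, where $\gamma=\gamma_{\theta(y)}(s)$ and $\rho=v_0-\theta^\pm=O(|r|)$. In particular $u^{in}_\e$ is Lipschitz. By \eqref{decay}, $\|u_\e^{in}-v_0\|_{L^1}\ls\e$ and $B_\e(0)\ls\e^2$.

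Using \eqref{flow} and $\gamma''=\p F(\gamma)$, we write
\begin{align*}
e_\e={}&\tfrac12|\nabla^\top u^{in}_\e|^2+\tfrac12|\p_rv_0|^2+(1-\phi)|\p_r\gamma|^2+\p_r(\p_r\gamma\cdot\rho)\\
&+\e^{-2}\big[F(\gamma+\rho)-F(\gamma)-\p F(\gamma)\cdot\rho\big]-\e^{-1}\phi\,\p_r\big[\dd_F(\gamma+\rho)-\dd_F(\gamma)\big].
\end{align*}
Both brackets vanish when $\gamma$ is replaced by $\theta^\pm$, because $v_0\in\mm_\pm$. So the first is $O(e^{-\lambda|s|}|\rho|^2)$. The second is $O(e^{-\lambda|s|}|\rho|)$: for bounded $s$ we use that $\dd_F$ is Lipschitz, and for large $|s|$ that it is smooth on $\UU_\pm$. Also $\nabla^\top u^{in}_\e=\nabla^\top v_0+O(e^{-\lambda|s|})$.

Integrate against $\jj\,dr$, and integrate the fourth and the last term by parts. Every term other than $\frac12|\nabla v_0|^2$ is then $O((1+s^2)e^{-\lambda|s|})$. Hence
\[
\e^{-1}E_\e(0)=\frac12\int_\O|\nabla v_0|^2+O(\e),
\]
and $\omega_\e=O(\e)$.\qed

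\section{Proof of Theorem \ref{counter}: a degenerate potential}\label{seccounter}

In this example, shallow traps accumulate at one minimal connection. The layer starts in a trap and does not have enough energy to leave it.

\subsection{The potential}
Let $\mathbb E=\{z\in\mathbb S^2:z_3=0\}$, $\mathbf e(\vartheta)=(\cos\vartheta,\sin\vartheta,0)$ and $z_*=\mathbf e(1)$. Choose points $z^k\in\mathbb S^2$ at height $2^{-k}$ with $z^k\to z_*$, and disjoint discs $D_k\subset\mathbb S^2$ of radius $2^{-k-3}$ centered at them. Let $\beta_k\in C_c^\infty(D_k;[0,1])$ be rescaled copies of one bump function, with $\beta_k(z^k)=1$. Put
\[
\mu_0(z)=\exp(-1/z_3^2),\qquad b_k=\min_{\p D_k}\mu_0,\qquad\e_k=b_k/k.
\]
Define $\mu=\mu_0\big(1-\sum_k(1-\tau_k)\beta_k\big)$, with $\tau_k=\e_k^3$. Since $\mu_0$ is flat on $\mathbb E$, the function $\mu\ge0$ is smooth. It vanishes exactly on $\mathbb E$, and
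\begin{equation}\label{trap}
\mu(z^k)\le\e_k^3,\qquad\mu\ge k\e_k\ \text{ on }\p D_k.
\end{equation}

Let
\[
\mm_+=\{0\},\qquad\mm_-=\{(1+\mu(z))z:z\in\mathbb S^2\},\qquad F=f(\dd_\mm^2).
\]
Here $f$ is smooth and nondecreasing, $f(s)=s$ for $s\le\delta_0^2$, $f(s)=2\delta_0^2$ for $s\ge2\delta_0^2$, and $\delta_0$ is small. With $G(\ell)=\int_0^\ell\sqrt{2f(x^2)}\,dx$ we have
\[
\min\{\dd_\pm,G(\tfrac34)\}=G\big(\min\{\dist(\cdot,\mm_\pm),\tfrac34\}\big),\qquad c_F=2G(\tfrac12).
\]
The minimal connections are the segments from $\mathbb E$ to $0$. So $K=\frac12\mathbb E$, $\PP=\{0\}\times\mathbb E$, and (N1) holds.

For $z,z'\in\mathbb S^2$,
\[
\big|(1+\mu(z'))z'-\tfrac12z\big|^2=\big(\tfrac12+\mu(z')\big)^2+\tfrac12(1+\mu(z'))|z-z'|^2.
\]
The function $\sqrt\mu$ is Lipschitz, because $\mu$ is smooth and nonnegative. Minimizing over $z'$ therefore gives
\begin{equation}\label{barrier}
\mu(z)\ls(\dd_++\dd_--c_F)(\tfrac12z)\qquad(z\in\mathbb S^2).
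\end{equation}

\subsection{The data}
Let $\O$ be the unit ball and $\mathbf g=\mathbf e(0)$. Let $\Sigma_t$ be the concentric shrinking sphere of initial radius $\frac12$, with $T$ less than its extinction time. Choose a smooth radial function $\vartheta_0:\overline\O\to[0,1]$, equal to $1$ near $\{r\ge-2\delta\}$ and to $0$ near $\p\O$.

Let $\vartheta^N$ and $\vartheta^D$ solve the heat equation in $\O_t^-$, with initial value $\vartheta_0$, zero on $\p\O$, and
\[
\p_\nu\vartheta^N=0,\qquad\vartheta^D=1\qquad\text{on }\Sigma_t.
\]
All compatibility conditions hold, so both are smooth up to the boundary. Since $\nabla\mu=0$ on $\mathbb E$, the maps $\mathbf e(\vartheta^N)$ and $\mathbf e(\vartheta^D)$ are harmonic heat flows into $\mm_-$. For such maps \eqref{trans} reads $\p_\nu\vartheta=0$. Thus $v=(0,\mathbf e(\vartheta^N))$ solves \eqref{limit}. By Hopf's lemma, $(0,\mathbf e(\vartheta^D))$ violates \eqref{trans} everywhere on $\Sigma_t$ for $t>0$.

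For $v(\cdot,0)$, the datum \eqref{data} has the form $\alpha_\e(r)\mathbf e(\vartheta_0)$ with $0\le\alpha_\e\le1$. Choose smooth radial maps $Z_k:\overline\O\to\mathbb S^2$ converging to $\mathbf e(\vartheta_0)$ in $C^1$, with $Z_k=z^k$ on $\{r\ge-2\delta\}$ and $Z_k=\mathbf g$ near $\p\O$. Put
\[
u^{in}_{\e_k}=\alpha_{\e_k}(r)\,(1+\mu(Z_k))Z_k.
\]
We compare this with \eqref{data}. For $|r|\le2\delta$, the distances to the two wells differ by $O(\e_k^3)$, and hence so do the values of $F$ and $\dd_F$. The norms of the gradients differ there by a factor $1+O(\e_k^3)$. For $|r|\ge2\delta$, both data take values in the wells, and their difference tends to zero in $C^1$. Writing the last term of $E_\e$ as $\int\psi_\e\div\xi$ and using Theorem \ref{init}, we conclude that $\omega_{\e_k}\to0$.

\subsection{The trace does not move}
The solutions $u_k=u_{\e_k}$ are radial, and continuous up to $t=0$. So \eqref{first} gives bounds on every line, uniformly in $t$. In particular $\int\kk[c]\,ds\ls\e_k$ for the curves \eqref{slice}. By Lemma \ref{oneD}(i), for large $k$ and all $t$, the map $u_k$ is close to $\mm_\pm$ at $r=\pm2\delta$.

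Split a line at any of its points, and estimate $\dd_-$ and $\dd_+$ there by the weighted lengths of the two parts. This gives
\[
(\dd_++\dd_--c_F)(u_k)\le\int\kk[c]\,ds\ls\e_k\qquad\text{for }|r|\le2\delta.
\]
By \eqref{trap} and \eqref{barrier}, for large $k$ we have $2u_k\notin\p D_k$ at all points with $|r|\le2\delta$ and $|u_k|=\frac12$.

Fix $t>0$. On the rectangle $[-2\delta,2\delta]\times[0,t]$, the continuous function $|u_k|-\frac12$ has opposite signs on the two lateral sides. Hence its zero set contains a continuum joining the bottom to the top. On the bottom, $2u_k=z^k$ at every zero. So $2u_k\in D_k$ on the whole continuum.

In particular, at time $t$ the line contains a point where $u_k\in\frac12D_k$. In the proof of Theorem \ref{weak}(iii), this point lies in $|s|\le L$, since $u_k$ is near the wells elsewhere. The limiting connection therefore passes through $\frac12z_*$. Consequently every subsequential limit $u$ has $u^-=z_*$ on $\Sigma_t$, for all $t$.

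It remains to identify $u^-$. It is a radial weak harmonic heat flow in an annulus, with $\nabla u^-\in L^\infty_tL^2_x$ and $\p_tu^-\in L^2$. Thus $\Delta u^-\in L^2_tL^1_x$, and radial symmetry gives $\nabla u^-\in L^2_tL^\infty_x$. The difference $\zeta=u^--\mathbf e(\vartheta^D)$ has zero initial and boundary values. Testing the two equations with $\zeta$, and using the bound for $N\cdot z$ in Lemma \ref{sff}, we get
\[
\frac d{dt}\int_{\O_t^-}|\zeta|^2\ls\big(1+\|\nabla u^-\|_{L^\infty}^2\big)\int_{\O_t^-}|\zeta|^2.
\]
Hence $\zeta=0$. The whole sequence therefore converges to $(0,\mathbf e(\vartheta^D))$.\qed

\appendix
\section{Proof of Proposition \ref{identity}}

We sum over repeated indices and integrate over $\O$. Let $e^0_\e=\frac12|\nabla u|^2+\e^{-2}F(u)$. By the transport formula, \eqref{GL} and $\dot u|_{\p\O}=0$,
\begin{align*}
\frac d{dt}\int e_\e^0&=\int\Big(\nabla u:\nabla\dot u+\e^{-2}\p F(u)\cdot\dot u-\p_jH_i\,\p_iu\cdot\p_ju+e^0_\e\div H\Big)\\
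&=\int\Big(-|\dot u|^2+\dot u\cdot\nabla u\,H-\p_jH_i\,\p_iu\cdot\p_ju+e_\e^0\div H\Big).
\end{align*}
By \eqref{geom},
\[
\frac d{dt}\int\xi\cdot\nabla\psi=\int\Big(-\xi_i\,\p_jH_i\,\p_j\psi-\dot\psi\div\xi+\xi\cdot\nabla\psi\,\div H\Big).
\]
This is a direct computation for smooth $\psi$, and it extends to Lipschitz $\psi$ by approximation.

Subtract $\e^{-1}$ times the second identity from the first. The terms linear in $\dot u$ add up to
\[
\dot u\cdot(\nabla u\,H+\e^{-1}p\div\xi)=\dot u\cdot(wH+\e^{-1}\sigma p).
\]
Since $\xi_j\p_jH=0$, the terms containing $\p_jH_i$ add up to
\[
-\p_jH_i\,(\p_iu-\e^{-1}\xi_ip)\cdot\p_ju=-\p_jH_i\,w_i\cdot w_j.
\]
The remaining terms are $-|\dot u|^2$ and $e_\e\div H$. This proves \eqref{dE}.

Since $0\le\psi\le c_F$, we have $B_\e=\int(c_F\1_{\O_t^+}-\psi)\eta(r)$. Both $\O_t^+$ and $\eta(r)$ are transported by $H$, which gives \eqref{dB}.\qed

\end{document}
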